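\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfH}{{\sf H}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathop{\rm Lip}\nolimits}
\newcommand{\Ent}{\mathop{\rm Ent}\nolimits}
\newcommand{\Ch}{{\rm Ch}}
\newcommand{\CD}{{\rm CD}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\prob}[1]{\mathscr P(#1)}
\newcommand{\ggamma}{{\mbox{\boldmath$\gamma$}}}
\newcommand{\wg}[1]{|\nabla #1|_w}
\newcommand{\fr}{\hfill$\blacksquare$}

\newenvironment{proof}{\par\medskip\noindent{\em Proof.}\rm}{\hfill$\square$\par\medbreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
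\newtheorem{remark}[theorem]{Remark}

\title{Regularity of the nonlinear heat flow and equivalence of curvature bounds in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete and separable metric space with a probability measure satisfies the curvature condition $\CD(K,\infty)$ if and only if the gradient flow of Cheeger's energy satisfies a dimension-free Harnack inequality. The flow may be nonlinear and geodesics may branch. In all these spaces we also obtain the sharp Lipschitz regularization of the flow and, for $K>0$, the sharp Gaussian isoperimetric inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

Lower bounds on the Ricci curvature can be expressed without smoothness in two ways. The first is the condition $\CD(K,\infty)$ of Lott-Villani \cite{LV} and Sturm \cite{Sturm}, which asks for $K$-convexity of the entropy along Wasserstein geodesics. The second goes through estimates on the heat semigroup, such as the gradient estimate of Bakry and \'Emery or the dimension-free Harnack inequality of Wang \cite{Wang97,Wang10}. Every metric measure space $(X,\sfd,\mm)$ carries a heat flow $\sfH_t$, namely the $L^2$-gradient flow of Cheeger's energy. Ambrosio, Gigli and Savar\'e studied this flow in \cite{AGS-calculus}, and in \cite{AGS-density} they combined it with the Hopf-Lax semigroup $Q_s$ to identify the various notions of weak gradient.

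In general $\sfH_t$ is not linear. The two approaches to curvature are known to agree when it is linear, that is, in the theory of $\RCD$ spaces \cite{AGS-riem,AGS-BE,EKS,AMS}. They also agree on smooth Finsler manifolds, where a Bochner formula is available \cite{OS14}. The nonsmooth theory relies on the contractivity of the flow in the Wasserstein distance, and this fails already in smooth non-Euclidean normed spaces \cite{OS12}. To our knowledge, for a general $\CD(K,\infty)$ space it was not known whether $\sfH_t$ preserves Lipschitz functions.

In this paper we show that linearity is not needed. Let $(X,\sfd)$ be complete and separable, let $\mm$ be a probability measure with full support, and set
$$
I_K(t):=\int_0^t\e^{2Kr}\,\d r,\qquad \Phi(z):=\frac1{\sqrt{2\pi}}\int_{-\infty}^z\e^{-r^2/2}\,\d r.
$$
Our main result, Theorem~\ref{thm:main}, states that $\CD(K,\infty)$ holds \emph{if and only if} Wang's inequality
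\begin{equation}\label{eq:harnack}
\bigl(\sfH_tf(y)\bigr)^\alpha\leq \sfH_t(f^\alpha)(x)\,
\exp\Bigl(\frac{\alpha\,\sfd^2(x,y)}{4(\alpha-1)I_K(t)}\Bigr)
\end{equation}
holds for all $t>0$, all $\alpha\in\R\setminus[0,1]$ and all $f$ bounded and bounded away from $0$. The single exponent $\alpha=-1$ is already sufficient. The same method gives, in every such $\CD(K,\infty)$ space and for bounded $f$, the estimates (Theorem~\ref{thm:regularity})
\begin{equation}\label{eq:intro-lip}
\Lip(\sfH_tf)\leq\frac{\|f\|_\infty}{\sqrt{\pi I_K(t)}},\qquad
\Lip(\sfH_tf)\leq\e^{-Kt}\Lip(f),
\end{equation}
and the commutation inequality between the two semigroups of \cite{AGS-density},
\begin{equation}\label{eq:commutation}
\sfH_t(Q_sf)\leq Q_{s\e^{2Kt}}(\sfH_tf).
\end{equation}
When $K>0$ it also gives the sharp Gaussian isoperimetric inequality (Theorem~\ref{thm:isop}): for every Borel set $A$ with $0<\mm(A)<1$,
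\begin{equation}\label{eq:isop}
\mm\bigl(\{x:\ \sfd(x,A)<r\}\bigr)\geq\Phi\bigl(\Phi^{-1}(\mm(A))+\sqrt K\,r\bigr)\qquad\forall r>0.
\end{equation}

None of these results requires local compactness, doubling, a non-branching condition, or smoothness or strict convexity of the infinitesimal norms. The inequality \eqref{eq:isop} is due to Bakry and Ledoux \cite{BL} for diffusion generators. It was extended to $\RCD(K,\infty)$ spaces in \cite{AM} and to Finsler manifolds in \cite{Ohta}, while the localization method of \cite{CM} covers essentially non-branching spaces of finite dimension. The inequality \eqref{eq:harnack} with $\alpha>1$ was proved for $\RCD(K,\infty)$ spaces in \cite{Li}. For linear semigroups, \eqref{eq:commutation} is the dual form of the Wasserstein contraction \cite{Kuwada,BGL}; our result shows that the dual form survives when the contraction is lost.

Our proof uses neither a Bochner formula nor a linearization of the flow. It is modelled on the doubling of variables of the theory of viscosity solutions \cite{CIL} and on the two-point estimates of Andrews and Clutterbuck \cite{AC}. In a smooth space one looks at a minimum point of
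$$
U(x)+V(y)+\frac{\sfd^2(x,y)}{2s}.
$$
There the gradients of $U$ and $V$ are tangent to the same geodesic, so that the second variation of the length controls $\Delta U(x)+\Delta V(y)$ even if $\Delta$ is nonlinear. We replace the two points by two measures and penalize their entropies; this leads to an entropy-transport problem of the kind studied in \cite{LMS}. The second variation is then replaced by a single application of the $\CD(K,\infty)$ inequality. Since we do not know in advance that solutions are continuous, the density in energy of Lipschitz functions proved in \cite{AGS-calculus,AGS-density} is essential at this point. For the converse implication we combine \eqref{eq:harnack} with Davies' integrated maximum principle \cite{Davies} and a minimax argument.

Here is the plan of the paper. Section~\ref{sec:prelim} collects what we need on weak gradients, the two semigroups and the entropy. In Section~\ref{sec:doubling} we study the penalized problem; this is the only place where the definition of $\CD(K,\infty)$ is used as an assumption. Section~\ref{sec:comparison} contains a comparison principle for pairs of solutions of the heat flow, from which all our estimates follow. We prove the equivalence of $\CD(K,\infty)$ and \eqref{eq:harnack} in Section~\ref{sec:equivalence}, and \eqref{eq:intro-lip}, \eqref{eq:commutation}, \eqref{eq:isop} in Section~\ref{sec:regularity}. Section~\ref{sec:comments} comments on the statements and on two cases that we do not treat, infinite measures and finite upper bounds on the dimension.

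\section{Preliminary facts}\label{sec:prelim}

Throughout, $(X,\sfd)$ is a complete and separable metric space and $\mm$ is a Borel probability measure whose support is $X$. We say that a property holds \emph{for $\mm$-a.e. $x$ and $y$} if there is an $\mm$-negligible set $N$ such that it holds for all $x,\,y\in X\setminus N$. Since $X\setminus N$ is dense, a function which is $L$-Lipschitz on $X\setminus N$ has a unique $L$-Lipschitz representative on $X$. We write $\Lip_b(X)$ for the space of bounded Lipschitz functions. By separability, a uniformly bounded and equi-Lipschitz sequence has a pointwise convergent subsequence.

\subsection{Slopes and weak gradients}

The slope and the ascending slope of $f:X\to\R$ are
$$
|\nabla f|(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{\sfd(x,y)},\qquad
|\nabla^+f|(x):=\limsup_{y\to x}\frac{(f(y)-f(x))^+}{\sfd(x,y)},
$$
both equal to $0$ at isolated points. We denote by $W^{1,2}$ the Sobolev space of $(X,\sfd,\mm)$ and by $\wg f$ the minimal relaxed slope of $f\in W^{1,2}$, which is also its minimal weak upper gradient. We use the following facts, see \cite{AGS-calculus} and \cite[Sections~4, 5, 7 and 8]{AGS-density}.
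\begin{itemize}
\item[(G1)] If Lipschitz functions $f_n$ converge to $f$ in $L^2(X,\mm)$, and $|\nabla f_n|\leq G_n$ with $G_n\to G$ in $L^2(X,\mm)$, then $f\in W^{1,2}$ and $\wg f\leq G$ $\mm$-a.e. Conversely, for every $f\in W^{1,2}$ there is such a sequence with $G=\wg f$. By truncation, if $f$ takes values in a compact interval we can require the same of $f_n$.
\item[(G2)] If $G\in L^2(X,\mm)$ is an upper gradient of $f\in L^2(X,\mm)$, then $f\in W^{1,2}$ and $\wg f\leq G$ $\mm$-a.e.
\end{itemize}
The ascending slope of $f\in\Lip_b(X)$ is an upper gradient: at a point where the composition of $f$ with a curve is differentiable, it suffices to take difference quotients from the side on which the composition increases. Hence
\begin{equation}\label{eq:ascending}
\wg f\leq|\nabla^+f|\leq|\nabla f|\qquad\text{$\mm$-a.e. in $X$.}
\end{equation}
If $u,\,k\in W^{1,2}$ and $\Xi$ is of class $C^1$ in a compact rectangle containing the image of $(u,k)$, then
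\begin{equation}\label{eq:chain}
\wg{\Xi(u,k)}\leq|\partial_1\Xi(u,k)|\,\wg u+|\partial_2\Xi(u,k)|\,\wg k\qquad\text{$\mm$-a.e. in $X$.}
\end{equation}
Indeed, this holds for the slopes of Lipschitz functions and passes to the limit by (G1). In particular $\wg{p(u)}=p'(u)\wg u$ if $u$ is bounded and $p\in C^1$ has positive derivative.

\subsection{The heat flow}

Cheeger's energy $\Ch(f):=\frac12\int\wg f^2\,\d\mm$, set to $+\infty$ out of $W^{1,2}$, is convex and lower semicontinuous in $L^2(X,\mm)$. If its subdifferential at $f$ is not empty we write $f\in D(\Delta)$, and $-\Delta f$ is the element of least norm in the subdifferential. The gradient flow $\sfH_t$ of $\Ch$ is a semigroup of contractions of $L^2(X,\mm)$. The curve $t\mapsto\sfH_tf$ is continuous in $[0,\infty)$, locally absolutely continuous in $(0,\infty)$, and satisfies $\frac{\d}{\d t}\sfH_tf=\Delta\sfH_tf$ for a.e. $t$. The flow preserves $\int f\,\d\mm$, as well as constant upper and lower bounds on $f$. We refer to \cite[Section~6]{AGS-density} for these facts. Since $\Ch(af+c)=a^2\Ch(f)$, we also have
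\begin{equation}\label{eq:affine}
\sfH_t(af+c)=a\,\sfH_tf+c\qquad\forall a,\,c\in\R.
\end{equation}

The following variant of \cite[Proposition~6.5]{AGS-density} is all that we need to know about $\Delta$.

\begin{lemma}[Integration by parts in two variables]\label{lem:parts}
Let $u\in D(\Delta)$, $k\in W^{1,2}$, and let $\Xi$ be as in \eqref{eq:chain}. Then
$$
-\int\Xi(u,k)\,\Delta u\,\d\mm\leq\int\Bigl(\partial_1\Xi(u,k)\,\wg u^2+|\partial_2\Xi(u,k)|\,\wg u\wg k\Bigr)\,\d\mm.
$$
\end{lemma}
\begin{proof}
Let $\zeta:=\Xi(u,k)$. For small $\delta>0$ we have $1+\delta\,\partial_1\Xi>0$, so that \eqref{eq:chain} gives
$$
\wg{(u+\delta\zeta)}\leq\wg u+\delta\bigl(\partial_1\Xi(u,k)\wg u+|\partial_2\Xi(u,k)|\wg k\bigr).
$$
We insert this bound in the inequality $-\delta\int\zeta\Delta u\,\d\mm\leq\Ch(u+\delta\zeta)-\Ch(u)$, divide by $\delta$ and let $\delta\downarrow0$.
\end{proof}

\subsection{The Hopf-Lax semigroup}

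For $k:X\to\R$ bounded and $s>0$ let
$$
Q_sk(x):=\inf_{y\in X}\ k(y)+\frac{\sfd^2(x,y)}{2s},\qquad Q_0k:=k.
$$
If $|k|\leq C$, only the points $y$ with $\sfd(x,y)\leq2\sqrt{Cs}$ matter in the infimum. Treating separately the pairs of points at distance smaller and larger than $2\sqrt{Cs}$, one finds
\begin{equation}\label{eq:QLip}
|Q_sk|\leq C,\qquad\Lip(Q_sk)\leq3\sqrt{C/s}.
\end{equation}
If $k\in\Lip_b(X)$, the map $s\mapsto Q_sk$ is Lipschitz in $[0,\infty)$ for the uniform norm, and for every $x\in X$
\begin{equation}\label{eq:HJ}
\frac{\d}{\d s}Q_sk(x)+\frac12|\nabla Q_sk|^2(x)\leq0
\end{equation}
for all but countably many $s>0$; see \cite[Sections~3 and 8.1]{AGS-density} and \cite[Section~3]{AGS-calculus}.

\subsection{The space $(\prob X,W_2)$ and the entropy}

Let $\mathcal A_s$ be the convex set of all pairs $(\varphi,\psi)$ of bounded Borel functions such that
$$
\varphi(x)+\psi(y)\leq\frac{\sfd^2(x,y)}{2s}\qquad\forall x,\,y\in X.
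$$
If $(\varphi,\psi)\in\mathcal A_s$, we can increase $\varphi$ to $Q_s(-\psi)$, or $\psi$ to $Q_s(-\varphi)$, without leaving $\mathcal A_s$. For finite nonnegative measures $\nu,\,\mu$ with the same mass, Kantorovich duality \cite[Theorem~5.10]{Villani} reads
\begin{equation}\label{eq:duality}
\min_{\gamma}\int\frac{\sfd^2}{2s}\,\d\ggamma
=\sup_{(\varphi,\psi)\in\mathcal A_s}\int\varphi\,\d\nu+\int\psi\,\d\mu
=\sup_{k\in\Lip_b(X)}\int Q_sk\,\d\mu-\int k\,\d\nu,
\end{equation}
where $\ggamma$ varies among the measures on $X\times X$ with marginals $\nu$ and $\mu$. For $\nu,\,\mu$ in the set $\prob X$ of probability measures, the common value is $W_2^2(\nu,\mu)/(2s)\in[0,\infty]$. The function $W_2$ is lower semicontinuous for the weak convergence.

The entropy of $\mu\in\prob X$ is $\Ent(\mu):=\int\rho\log\rho\,\d\mm$ if $\mu=\rho\mm$, and $+\infty$ if $\mu$ is not absolutely continuous. It is nonnegative, convex and weakly lower semicontinuous, and its sublevels are weakly compact. For $k$ bounded and Borel we have Gibbs' inequality
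\begin{equation}\label{eq:gibbs}
\int k\,\d\mu\leq\Ent(\mu)+\log\int\e^k\,\d\mm,
\end{equation}
with equality when $\mu$ is a multiple of $\e^k\mm$.

\begin{definition}[The condition $\CD(K,\infty)$, \cite{Sturm}]
Let $K\in\R$. The space $(X,\sfd,\mm)$ satisfies $\CD(K,\infty)$ if any $\mu_0,\,\mu_1\in\prob X$ with finite second moment and finite entropy are joined by at least one constant speed $W_2$-geodesic $(\mu_\tau)_{\tau\in[0,1]}$ such that, for all $\tau\in[0,1]$,
\begin{equation}\label{eq:CD}
\Ent(\mu_\tau)\leq(1-\tau)\Ent(\mu_0)+\tau\Ent(\mu_1)-\frac K2\tau(1-\tau)W_2^2(\mu_0,\mu_1).
\end{equation}
\end{definition}

Finally we recall the minimax theorem, in the form of \cite[Theorem~2.4]{LMS}. Let $\mathcal M$, $\mathcal N$ be nonempty convex sets, $\mathcal M$ being endowed with a Hausdorff topology. Let $L:\mathcal M\times\mathcal N\to\R$ be convex and lower semicontinuous in the first variable and concave in the second one. If $L(\cdot,n_0)$ has compact sublevels for some $n_0\in\mathcal N$, and $\sup_{\mathcal N}\inf_{\mathcal M}L<\infty$, then
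\begin{equation}\label{eq:minimax}
\min_{\mathcal M}\sup_{\mathcal N}L=\sup_{\mathcal N}\inf_{\mathcal M}L.
\end{equation}

\section{Doubling of variables with entropic penalization}\label{sec:doubling}

In this section we fix $s,\,\eps,\,C>0$ and two Borel functions $U,\,V:X\to[-C,C]$. The inequality $U(x)+V(y)+\sfd^2(x,y)/(2s)\geq0$ means that $(-U,-V)\in\mathcal A_s$. We measure its failure by minimizing on $\mathcal A_s$ the functional
\begin{equation}\label{eq:F}
\mathcal F(\varphi,\psi):=\int\e^{-(U+\varphi)/\eps}\,\d\mm+\int\e^{-(V+\psi)/\eps}\,\d\mm.
\end{equation}

\begin{proposition}[Structure of the minimizer]\label{prop:structure}
The functional $\mathcal F$ has a unique minimizer $(\varphi,\psi)$ in $\mathcal A_s$ with continuous components. These are bounded by $C$ and have Lipschitz constant at most $3\sqrt{C/s}$. Set
\begin{equation}\label{eq:densities}
\rho:=\e^{-(U+\varphi)/\eps},\qquad\eta:=\e^{-(V+\psi)/\eps},\qquad g(x,y):=\frac{\sfd(x,y)}s.
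\end{equation}
Then $\rho\mm$ and $\eta\mm$ have the same mass, and they are the marginals of a measure $\ggamma$ on $X\times X$ such that, for $\ggamma$-a.e. $(x,y)$,
\begin{equation}\label{eq:contact}
\varphi(x)+\psi(y)=\frac s2g^2,\qquad g^2\leq\frac{4C}s,\qquad\wg\varphi(x)\leq g,\qquad\wg\psi(y)\leq g.
\end{equation}
\end{proposition}
\begin{proof}
Let $[z]:=\max\{-C,\min\{z,C\}\}$ and let $(\varphi,\psi)\in\mathcal A_s$. Since $z\mapsto[z]$ is odd, nondecreasing and $1$-Lipschitz, we have $[z]+[z']\leq(z+z')^+$, so that $([\varphi],[\psi])\in\mathcal A_s$. For $|c|\leq C$, the derivative of $z\mapsto\e^{-(c+z)/\eps}$ is at least $-1/\eps$ in $[C,\infty)$ and at most $-1/\eps$ in $(-\infty,-C]$. Hence
$$
\e^{-(c+[z])/\eps}-\e^{-(c+z)/\eps}\leq\frac{z-[z]}\eps\qquad\forall z\in\R.
$$
The function $z\mapsto z-[z]$ is odd and nondecreasing, and $\varphi+\psi\leq0$ on $X$. Therefore $(\varphi-[\varphi])+(\psi-[\psi])\leq0$, and truncation does not increase $\mathcal F$. Neither does the replacement of $\varphi$ by $Q_s(-\psi)$, followed by that of $\psi$ by $Q_s(-\varphi)$. By \eqref{eq:QLip} there is thus a minimizing sequence which satisfies the bounds in the statement, and a pointwise limit of a subsequence is a minimizer. Uniqueness follows from strict convexity, because $\mm$ has full support.

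Differentiating $\mathcal F$ along segments in $\mathcal A_s$ we get
$$
\int\varphi'\rho\,\d\mm+\int\psi'\eta\,\d\mm\leq\int\varphi\rho\,\d\mm+\int\psi\eta\,\d\mm\qquad\forall(\varphi',\psi')\in\mathcal A_s.
$$
The choice $(\varphi',\psi')=(\varphi+c,\psi-c)$, $c\in\R$, shows that the two masses agree. Then $(\varphi,\psi)$ attains the supremum in \eqref{eq:duality}, so that any optimal $\ggamma$ satisfies the first relation in \eqref{eq:contact}, and hence the second one. At a pair $(x,y)$ where the first relation holds,
$$
\varphi(x')-\varphi(x)\leq\frac{\sfd^2(x',y)-\sfd^2(x,y)}{2s}\qquad\forall x'\in X,
$$
whence $|\nabla^+\varphi|(x)\leq g(x,y)$. The same holds for $\psi$. We conclude by \eqref{eq:ascending}, since the marginals of $\ggamma$ are absolutely continuous.
\end{proof}

At a minimum point of $U(x)+V(y)+\sfd^2(x,y)/(2s)$ in a smooth space, both gradients have length $g(x,y)$. The next result is a one-sided version of this fact which is precise up to the first order in $\eps$. The curvature appears in the first order term.

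\begin{proposition}[The effect of curvature]\label{prop:key}
Assume that $\CD(K,\infty)$ holds and that $U,\,V\in W^{1,2}$. Then, with the notation of Proposition~\ref{prop:structure},
\begin{equation}\label{eq:key}
2(1+\eps Ks)\int g^2\,\d\ggamma\leq\int\wg U^2\rho\,\d\mm+\int\wg V^2\eta\,\d\mm.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1.} We prove \eqref{eq:key} for Lipschitz $U,\,V$, with slopes in place of weak gradients. Let $M$ be the mass of $\ggamma$, and set $\nu:=\rho\mm/M$, $\mu:=\eta\mm/M$, $W:=W_2(\nu,\mu)$. Then $\int g^2\,\d\ggamma=MW^2/s^2$, and we can assume $W>0$.

By \eqref{eq:gibbs}, $\nu$ minimizes $\nu'\mapsto\eps\Ent(\nu')+\int(U+\varphi)\,\d\nu'$ in $\prob X$, and $\mu$ minimizes the analogous functional with $V+\psi$. In addition $W_2^2(\nu',\mu')/(2s)-\int\varphi\,\d\nu'-\int\psi\,\d\mu'$ is nonnegative and vanishes at $(\nu,\mu)$. Adding up, we see that $(\nu,\mu)$ minimizes
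\begin{equation}\label{eq:primal}
(\nu',\mu')\mapsto\int U\,\d\nu'+\int V\,\d\mu'+\frac{W_2^2(\nu',\mu')}{2s}+\eps\Ent(\nu')+\eps\Ent(\mu').
\end{equation}

For every $\tau\in(0,1/2)$ there exist $\nu',\,\mu'\in\prob X$ such that
\begin{equation}\label{eq:inward}
\begin{gathered}
W_2(\nu,\nu')\leq\tau W,\qquad W_2(\mu,\mu')\leq\tau W,\qquad W_2(\nu',\mu')\leq(1-2\tau)W,\\
\Ent(\nu')+\Ent(\mu')\leq\Ent(\nu)+\Ent(\mu)-K\tau(1-\tau)W^2.
\end{gathered}
\end{equation}
If $\nu$ and $\mu$ have finite second moments, we take the points $\tau$ and $1-\tau$ of the geodesic in \eqref{eq:CD}. Otherwise we apply this remark to the marginals of the normalized restrictions of $\ggamma$ to $B_n\times B_n$, where $B_n$ are balls increasing to $X$. These restrictions are optimal, their costs converge, and the densities of their marginals converge boundedly. The corresponding intermediate measures have bounded entropy, and any weak limit point satisfies \eqref{eq:inward} by lower semicontinuity.

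Using $(\nu',\mu')$ as a competitor in \eqref{eq:primal} we obtain
\begin{equation}\label{eq:competitor}
\Bigl(\frac2s+\eps K\Bigr)\tau(1-\tau)W^2\leq\int U\,\d(\nu'-\nu)+\int V\,\d(\mu'-\mu).
\end{equation}
For $\delta>0$ let $L_\delta(x)$ be the supremum of $|U(x')-U(x)|/\sfd(x,x')$ over $0<\sfd(x,x')<\delta$, equal to $0$ if there is no such $x'$. Then
$$
|U(x')-U(x)|\leq L_\delta(x)\,\sfd(x,x')+\frac{\Lip(U)}\delta\,\sfd^2(x,x')\qquad\forall x,\,x'\in X.
$$
Integration against an optimal plan between $\nu$ and $\nu'$ gives
$$
\int U\,\d(\nu'-\nu)\leq\tau W\|L_\delta\|_{L^2(\nu)}+\frac{\Lip(U)}\delta\tau^2W^2,
$$
and the term containing $V$ is estimated in the same way. We divide \eqref{eq:competitor} by $\tau W$ and let first $\tau\downarrow0$ and then $\delta\downarrow0$, to find
$$
(2+\eps Ks)\frac Ws\leq\bigl\||\nabla U|\bigr\|_{L^2(\nu)}+\bigl\||\nabla V|\bigr\|_{L^2(\mu)}.
$$
If $1+\eps Ks\leq0$ there is nothing to prove. Otherwise we square and use the inequalities $(2+\eps Ks)^2\geq4(1+\eps Ks)$ and $(a+b)^2\leq2a^2+2b^2$.

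\emph{Step 2.} In the general case we use (G1) to find Lipschitz functions $U_n,\,V_n$ with values in $[-C,C]$, converging $\mm$-a.e. to $U,\,V$, whose slopes are dominated by functions converging in $L^2(X,\mm)$ to $\wg U$, $\wg V$. Let $\varphi_n,\,\psi_n,\,\rho_n,\,\eta_n,\,\ggamma_n$ be given by Proposition~\ref{prop:structure}. Along a subsequence $(\varphi_n,\psi_n)$ converges pointwise to a Lipschitz pair in $\mathcal A_s$. By dominated convergence this pair minimizes $\mathcal F$, hence it is $(\varphi,\psi)$. It follows that $\rho_n\to\rho$ and $\eta_n\to\eta$ boundedly $\mm$-a.e., and that
$$
\frac s2\int g^2\,\d\ggamma_n=\int(\varphi_n\rho_n+\psi_n\eta_n)\,\d\mm\ \longrightarrow\ \int(\varphi\rho+\psi\eta)\,\d\mm=\frac s2\int g^2\,\d\ggamma.
$$
We can therefore pass to the limit in the inequality of Step~1.
\end{proof}

\section{Two-point comparison along the heat flow}\label{sec:comparison}

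We now let $U$ and $V$ evolve. If $p(U_t)$ solves the heat equation, then formally
$$
\partial_tU_t=\Delta U_t+\frac{p''(U_t)}{p'(U_t)}\wg{U_t}^2.
$$
We allow any $p$ for which $p''/p'$ is affine and nonincreasing; this includes the identity, the exponentials and $\Phi$.

\begin{theorem}[Comparison principle]\label{thm:comparison}
Assume that $\CD(K,\infty)$ holds. Let $a_1,\,a_2\in\R$, $\lambda\geq0$, and let $p_1,\,p_2\in C^2(\R)$ satisfy $p_i'>0$ and $p_i''(z)/p_i'(z)=a_i-\lambda z$. Given bounded Borel functions $U_0,\,V_0$, define $U_t,\,V_t$ by
$$
p_1(U_t)=\sfH_t\bigl(p_1(U_0)\bigr),\qquad p_2(V_t)=\sfH_t\bigl(p_2(V_0)\bigr).
$$
Let $s:[0,T]\to(0,\infty)$ and $\beta:[0,T]\to\R$ be $C^1$ functions such that, in $[0,T]$,
\begin{equation}\label{eq:ode}
\beta'+\Bigl(\frac{s'}2-Ks\Bigr)z\leq\Bigl(a_1+a_2-\lambda\beta+\frac{\lambda s}2z\Bigr)z\qquad\forall z\geq0.
\end{equation}
If the inequality
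\begin{equation}\label{eq:twopoint}
U_t(x)+V_t(y)+\frac{\sfd^2(x,y)}{2s_t}\geq\beta_t
\end{equation}
holds for $t=0$ and all $x,\,y\in X$, then it holds for $t=T$ and $\mm$-a.e. $x$ and $y$.
\end{theorem}
\begin{proof}
Write $\kappa_i(z):=a_i-\lambda z$. By the maximum principle there are constants $C,\,A\geq1$ such that, for a suitable choice of representatives,
$$
|U_t|,\ |V_t-\beta_t|\leq C,\qquad|\kappa_1(U_t)|,\ |\kappa_2(V_t)|\leq A\qquad\forall t\in[0,T].
$$
The curves $U_t,\,V_t$ are continuous in $[0,T]$ and locally absolutely continuous in $(0,T]$ with values in $L^2(X,\mm)$. Fix $\eps\in(0,1/(4A))$ and let $Y(t)$ be the minimum on $\mathcal A_{s_t}$ of the functional \eqref{eq:F} relative to the pair $(U_t,V_t-\beta_t)$. The competitor $(-U_0,\beta_0-V_0)$ shows that $Y(0)\leq2$. We will bound $Y(T)$ independently of $\eps$.

\emph{Step 1: the derivative of $Y$.} If $(\varphi,\psi)$ is the minimizer at time $t$, then $(s_t/s_r)(\varphi,\psi)\in\mathcal A_{s_r}$. Hence
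\begin{equation}\label{eq:touch}
Y(r)\leq\int\exp\Bigl(-\frac1\eps\bigl(U_r+\frac{s_t}{s_r}\varphi\bigr)\Bigr)\,\d\mm
+\int\exp\Bigl(-\frac1\eps\bigl(V_r-\beta_r+\frac{s_t}{s_r}\psi\bigr)\Bigr)\,\d\mm
\end{equation}
for all $r\in[0,T]$, with equality for $r=t$. Since all exponents are uniformly bounded, $|Y(r)-Y(t)|$ is at most a constant, depending on $\eps$, times $\|U_r-U_t\|_2+\|V_r-V_t\|_2+|r-t|$. So $Y$ is continuous in $[0,T]$ and locally absolutely continuous in $(0,T]$.

Fix $t\in(0,T)$ at which $Y$ is differentiable and both heat equations hold, and drop it from the notation. Let $\rho,\,\eta,\,g,\,\ggamma$ be given by Proposition~\ref{prop:structure}; the mass of $\ggamma$ is $Y/2$. The two sides of \eqref{eq:touch} have the same derivative at $r=t$. Using $\int(\varphi\rho+\psi\eta)\,\d\mm=\frac s2\int g^2\,\d\ggamma$ we find
\begin{equation}\label{eq:Yprime}
\eps Y'=-\int\rho\,\partial_tU\,\d\mm-\int\eta\,\partial_tV\,\d\mm+\int\Bigl(\beta'+\frac{s'}2g^2\Bigr)\,\d\ggamma.
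\end{equation}

\emph{Step 2: integration by parts.} Let $u:=p_1(U)$, so that $\partial_tU=\Delta u/p_1'(U)$ and $\wg u=p_1'(U)\wg U$. By \eqref{eq:densities} we can write $\rho/p_1'(U)=\Xi(u,\varphi)$, where $\Xi$ is of class $C^1$ and
$$
\partial_1\Xi(u,\varphi)=-\frac{\rho}{p_1'(U)^2}\Bigl(\frac1\eps+\kappa_1(U)\Bigr),\qquad
\partial_2\Xi(u,\varphi)=-\frac{\rho}{\eps\,p_1'(U)}.
$$
Set $G_1(x,y):=\wg U(x)$ and $G_2(x,y):=\wg V(y)$. Lemma~\ref{lem:parts} and \eqref{eq:contact} give
\begin{align*}
-\int\rho\,\partial_tU\,\d\mm&\leq\int\Bigl(\frac{G_1(g-G_1)}\eps-\kappa_1(U(x))\,G_1^2\Bigr)\,\d\ggamma\\
&=\int\Bigl(\frac{g^2-G_1^2}{2\eps}-\frac{(G_1-g)^2}{2\eps}-\kappa_1(U(x))\,G_1^2\Bigr)\,\d\ggamma.
\end{align*}
Since $4\eps A\leq1$, we have
$$
A|G_1^2-g^2|\leq A(G_1-g)^2+2Ag|G_1-g|\leq\frac{(G_1-g)^2}{2\eps}+4\eps A^2g^2.
$$
Therefore
$$
-\int\rho\,\partial_tU\,\d\mm\leq\int\Bigl(\frac{g^2-G_1^2}{2\eps}-\kappa_1(U(x))\,g^2+4\eps A^2g^2\Bigr)\,\d\ggamma.
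$$
The analogous inequality holds for $V$, with $\psi-\beta$ in the role of $\varphi$.

\emph{Step 3: the curvature term.} Proposition~\ref{prop:key} says precisely that
$$
\int\frac{2g^2-G_1^2-G_2^2}{2\eps}\,\d\ggamma\leq-Ks\int g^2\,\d\ggamma.
$$
Inserting this and the result of Step~2 in \eqref{eq:Yprime} we get
$$
\eps Y'\leq\int\Bigl[\beta'+\Bigl(\frac{s'}2-Ks-a_1-a_2+\lambda\bigl(U(x)+V(y)\bigr)+8\eps A^2\Bigr)g^2\Bigr]\,\d\ggamma.
$$
By \eqref{eq:densities} and \eqref{eq:contact}, for $\ggamma$-a.e. $(x,y)$ we have
$$
U(x)+V(y)=\beta-\frac s2g^2-\eps\log\rho(x)-\eps\log\eta(y).
$$
Thus \eqref{eq:ode} with $z=g^2$ disposes of all terms which do not contain $\eps$, and we are left with
$$
Y'\leq\int g^2\bigl(8A^2+\lambda\log^-\rho(x)+\lambda\log^-\eta(y)\bigr)\,\d\ggamma
\leq\frac{4C}{\min s}\bigl(4A^2Y+\lambda\bigr).
$$
Here $\log^-$ is the negative part of the logarithm, and we used that $r\log^-r\leq1/2$ for all $r>0$. By Gronwall's lemma, $Y(T)$ is bounded independently of $\eps$.

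\emph{Step 4: conclusion.} Let $(\varphi_\eps,\psi_\eps)$ be the minimizer at time $T$. The bounds of Proposition~\ref{prop:structure} do not depend on $\eps$, so along a sequence $\eps\downarrow0$ these pairs converge pointwise to some $(\varphi,\psi)\in\mathcal A_{s_T}$. Fatou's lemma and the bound on $Y(T)$ force $U_T+\varphi\geq0$ and $V_T-\beta_T+\psi\geq0$ $\mm$-a.e. This gives \eqref{eq:twopoint} at time $T$.
\end{proof}

\section{Equivalence of curvature bounds}\label{sec:equivalence}

To recover the convexity of the entropy from the heat flow we need one more estimate, which holds without any curvature assumption. It is the integrated maximum principle of Davies \cite{Davies}; see \cite{OS09} for this method in the Finsler setting. As in Kuwada's lemma \cite[Lemma~7.2]{AGS-density}, the Hamilton-Jacobi inequality is used to absorb a gradient term produced by the heat flow.

\begin{lemma}[Integrated maximum principle]\label{lem:davies}
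For $f\in L^\infty(X,\mm)$, $k\in\Lip_b(X)$ and $t>0$ it holds
$$
\int(\sfH_tf)^2\e^{-k}\,\d\mm\leq\int f^2\e^{-Q_tk}\,\d\mm.
$$
\end{lemma}
\begin{proof}
For $r\in[0,t]$ set $u_r:=\sfH_rf$ and $w_r:=\exp(-Q_{t-r}k)$. The function $r\mapsto\int u_r^2w_r\,\d\mm$ is continuous in $[0,t]$ and locally absolutely continuous in $(0,t)$. For a.e. $r$, Lemma~\ref{lem:parts} with $\Xi(z,z')=-zz'$ gives
$$
2\int u_rw_r\Delta u_r\,\d\mm\leq2\int\bigl(|u_r|\wg{u_r}\wg{w_r}-w_r\wg{u_r}^2\bigr)\,\d\mm
\leq\int u_r^2\,\frac{\wg{w_r}^2}{2w_r}\,\d\mm.
$$
By \eqref{eq:HJ}, \eqref{eq:ascending} and Fubini's theorem, for a.e. $r$ we also have
$$
\partial_rw_r\leq-\frac12w_r|\nabla Q_{t-r}k|^2\leq-\frac{\wg{w_r}^2}{2w_r}\qquad\text{$\mm$-a.e. in $X$.}
$$
Hence $\int u_r^2w_r\,\d\mm$ is nonincreasing.
\end{proof}

\begin{theorem}[Curvature and Harnack inequality]\label{thm:main}
Let $(X,\sfd)$ be a complete and separable metric space, let $\mm$ be a Borel probability measure with full support and let $K\in\R$. The following properties are equivalent:
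\begin{itemize}
\item[(i)] $(X,\sfd,\mm)$ satisfies $\CD(K,\infty)$;
\item[(ii)] for all $\alpha\in\R\setminus[0,1]$, all $t>0$ and all Borel $f$ with $0<\inf f\leq\sup f<\infty$, the Harnack inequality \eqref{eq:harnack} holds for $\mm$-a.e. $x$ and $y$;
\item[(iii)] for all $t$ and $f$ as in (ii),
\begin{equation}\label{eq:harnack-1}
\sfH_tf(x)\,\sfH_t(1/f)(y)\geq\exp\Bigl(-\frac{\sfd^2(x,y)}{8I_K(t)}\Bigr)\qquad\text{for $\mm$-a.e. $x$ and $y$.}
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii). We can approximate $f$ in $L^2(X,\mm)$ by Lipschitz functions with the same bounds, and $\sfH_t$ is continuous in $L^2(X,\mm)$. Hence we can assume that $f$ is Lipschitz. We apply Theorem~\ref{thm:comparison} with
$$
p_1(z)=\e^z,\qquad p_2(z)=-\alpha\,\e^{-z/\alpha},\qquad U_0=-V_0=\alpha\log f,
$$
so that $a_1=1$, $a_2=-1/\alpha$ and $\lambda=0$. By \eqref{eq:affine}, $U_t=\log\sfH_t(f^\alpha)$ and $V_t=-\alpha\log\sfH_tf$. For $\sigma>0$ we choose
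$$
s_t:=\sigma\e^{2Kt}+2\Bigl(1-\frac1\alpha\Bigr)I_K(t),\qquad\beta_t:=-\frac\sigma2\Lip(U_0)^2.
$$
Then $s_t>0$, because $\alpha\notin[0,1]$, and \eqref{eq:ode} holds with equality. Young's inequality gives \eqref{eq:twopoint} for $t=0$. We thus obtain \eqref{eq:twopoint} for every $t>0$, and \eqref{eq:harnack} follows as $\sigma\downarrow0$ along a sequence.

(ii)$\Rightarrow$(iii). This is the case $\alpha=-1$.

(iii)$\Rightarrow$(i). Let $\mu_0,\,\mu_1$ have finite second moment and finite entropy. Set $W:=W_2(\mu_0,\mu_1)$ and $E:=\Ent(\mu_0)+\Ent(\mu_1)$. Given $t>0$ and $k_0,\,k_1\in\Lip_b(X)$, let
$$
f:=\exp\Bigl(\frac{Q_tk_0-Q_tk_1}4\Bigr),\qquad Z:=\int\exp\Bigl(-\frac{Q_tk_0+Q_tk_1}2\Bigr)\,\d\mm.
$$
By Lemma~\ref{lem:davies}, applied to $(f,k_0)$ and to $(1/f,k_1)$,
$$
\int(\sfH_tf)^2\e^{-k_0}\,\d\mm\leq Z,\qquad\int\bigl(\sfH_t(1/f)\bigr)^2\e^{-k_1}\,\d\mm\leq Z.
$$
Hence \eqref{eq:gibbs} gives
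$$
\int\bigl(2\log\sfH_tf-k_0\bigr)\,\d\mu_0+\int\bigl(2\log\sfH_t(1/f)-k_1\bigr)\,\d\mu_1\leq E+2\log Z.
$$
Since $\mu_0,\,\mu_1\ll\mm$, we can integrate the logarithm of \eqref{eq:harnack-1} against an optimal plan between $\mu_0$ and $\mu_1$. Combining the result with the previous inequality we get
\begin{equation}\label{eq:PL}
-2\log Z-\int k_0\,\d\mu_0-\int k_1\,\d\mu_1\leq E+\frac{W^2}{4I_K(t)}.
\end{equation}
By \eqref{eq:gibbs} again, the left hand side is the minimum of
$$
L\bigl(\nu,(k_0,k_1)\bigr):=2\Ent(\nu)+\sum_{i=0}^1\Bigl(\int Q_tk_i\,\d\nu-\int k_i\,\d\mu_i\Bigr)
$$
among all $\nu\in\prob X$ with finite entropy. The function $L$ is convex and weakly lower semicontinuous in $\nu$, it is concave in $(k_0,k_1)$, and $L(\cdot,(0,0))$ has compact sublevels. Therefore \eqref{eq:PL}, \eqref{eq:minimax} and \eqref{eq:duality} provide $\nu_t\in\prob X$ such that
\begin{equation}\label{eq:almostmid}
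2\Ent(\nu_t)+\frac{W_2^2(\mu_0,\nu_t)+W_2^2(\nu_t,\mu_1)}{2t}\leq E+\frac{W^2}{4I_K(t)}.
\end{equation}

We now let $t\downarrow0$, using $1/I_K(t)=1/t-K+O(t)$. The sum of the two squared distances in \eqref{eq:almostmid} is at least $W^2/2$ by the triangle inequality, and the entropy is nonnegative. Hence
$$
\Ent(\nu_t)\leq\frac E2-\frac K8W^2+O(t),\qquad W_2^2(\mu_0,\nu_t)+W_2^2(\nu_t,\mu_1)\leq\frac{W^2}2+O(t).
$$
By the first bound, $\nu_t$ has a weak limit point $\mu_{1/2}$. By lower semicontinuity
$$
W_2(\mu_0,\mu_{1/2})=W_2(\mu_{1/2},\mu_1)=\frac W2,\qquad\Ent(\mu_{1/2})\leq\frac E2-\frac K8W^2.
$$
In particular $\mu_{1/2}$ has finite second moment and finite entropy, so the construction can be iterated. We obtain measures $\mu_\tau$, for dyadic $\tau$, with $W_2(\mu_\tau,\mu_{\tau'})=|\tau-\tau'|W$. At each bisection the function $\Ent(\mu_\tau)+\frac K2\tau(1-\tau)W^2$ is bounded at the new point by the mean of its values at the two neighbouring points. By induction, \eqref{eq:CD} holds for dyadic $\tau$. Completeness of the Wasserstein space and lower semicontinuity of the entropy extend the geodesic and the inequality to all $\tau\in[0,1]$.
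\end{proof}

\section{Regularizing effect and isoperimetric inequality}\label{sec:regularity}

In this section we assume that $\CD(K,\infty)$ holds, and we apply the comparison principle with $p_1=p_2=\Phi$. The following estimate is close in spirit to the isoperimetric-type Harnack inequalities proved for diffusion semigroups in \cite{BGL}.

\begin{proposition}[Gaussian two-point estimate]\label{prop:gauss}
Let $U_0,\,V_0$ be bounded Borel functions, and let $c_0>0$, $b_0\geq0$ be such that $U_0(x)+V_0(y)+c_0\sfd(x,y)\geq b_0$ for all $x,\,y\in X$. Define $U_t,\,V_t$ by $\Phi(U_t)=\sfH_t(\Phi(U_0))$, $\Phi(V_t)=\sfH_t(\Phi(V_0))$, and set
$$
c_t:=\bigl(\e^{2Kt}c_0^{-2}+2I_K(t)\bigr)^{-1/2},\qquad b_t:=\frac{b_0}{c_0}\,\e^{Kt}c_t.
$$
Then, for every $T>0$, we have $U_T(x)+V_T(y)+c_T\sfd(x,y)\geq b_T$ for $\mm$-a.e. $x$ and $y$.
\end{proposition}
\begin{proof}
Here $a_1=a_2=0$ and $\lambda=1$. Notice that $c'=-Kc-c^3$ and $b'=-c^2b$. Given $\sigma>0$, let $s$ solve the linear equation
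$$
s'=(2K+3c^2)s-2b\quad\text{in $[0,T]$},\qquad s_T=\sigma.
$$
Since $b\geq0$, the variation of constants formula shows that $s>0$ in $[0,T]$. Setting $\beta:=b-c^2s/2$, we compute
$$
\beta'=-\frac{c^4s}2,\qquad\frac{s'}2-Ks+\beta=c^2s.
$$
Thus \eqref{eq:ode} reduces to $-\frac s2(z-c^2)^2\leq0$. The inequality $c_0\sfd\leq\sfd^2/(2s_0)+c_0^2s_0/2$ gives \eqref{eq:twopoint} for $t=0$. By Theorem~\ref{thm:comparison},
$$
U_T(x)+V_T(y)+\frac{\sfd^2(x,y)}{2\sigma}+\frac{c_T^2\sigma}2\geq b_T\qquad\text{for $\mm$-a.e. $x$ and $y$.}
$$
We conclude by taking the infimum over rational $\sigma>0$.
\end{proof}

\begin{theorem}[Regularizing effect]\label{thm:regularity}
Let $f$ be bounded and Borel, and let $t>0$. Then $\sfH_tf$ has a Lipschitz representative, and this representative satisfies \eqref{eq:intro-lip} and, for all $s>0$, \eqref{eq:commutation}. If $f$ takes values in a compact subinterval of $(0,1)$, then
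\begin{equation}\label{eq:BL}
\Lip\bigl(\Phi^{-1}(\sfH_tf)\bigr)\leq\frac1{\sqrt{2I_K(t)}}.
\end{equation}
\end{theorem}
\begin{proof}
We start from \eqref{eq:BL}. By approximation in $L^2(X,\mm)$ we can assume that $f$ is Lipschitz. We apply Proposition~\ref{prop:gauss} with $U_0=-V_0=\Phi^{-1}(f)$, $b_0=0$ and any $c_0>\Lip(U_0)$. By \eqref{eq:affine} we have $V_t=-U_t$, so that $U_t$ has a $c_t$-Lipschitz representative, and $c_t\leq(2I_K(t))^{-1/2}$.

For a general bounded $f$ we apply \eqref{eq:BL} to $(1+f/c)/2$ with $c>\|f\|_\infty$. Since $\Phi'\leq(2\pi)^{-1/2}$, this gives $\Lip(\sfH_tf)\leq c/\sqrt{\pi I_K(t)}$, and hence the first estimate in \eqref{eq:intro-lip}.

Next we use Theorem~\ref{thm:comparison} with $p_1(z)=p_2(z)=z$, $s_t=\sigma\e^{2Kt}$ and $\beta$ constant. The choice $U_0=f$, $V_0=-Q_\sigma f$, $\beta=0$ gives
$$
\sfH_t(Q_\sigma f)(y)\leq\sfH_tf(x)+\frac{\sfd^2(x,y)}{2\sigma\e^{2Kt}}.
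$$
By continuity this holds for all $x,\,y\in X$, which proves \eqref{eq:commutation}. If $f$ is Lipschitz, the choice $U_0=-V_0=f$, $\beta=-\sigma\Lip(f)^2/2$ gives
$$
\sfH_tf(y)-\sfH_tf(x)\leq\frac\sigma2\Lip(f)^2+\frac{\sfd^2(x,y)}{2\sigma\e^{2Kt}},
$$
and the second estimate in \eqref{eq:intro-lip} follows by minimizing in $\sigma$.
\end{proof}

\begin{remark}{\rm
With the continuous representatives, \eqref{eq:harnack} holds for all $x,\,y\in X$. Another consequence concerns eigenfunctions: if $u$ is bounded and $\Delta u=-\theta u$ for some $\theta\in\R$, then $\sfH_tu=\e^{-\theta t}u$ by homogeneity, and therefore $u$ has a Lipschitz representative.}\fr
\end{remark}

\begin{theorem}[Gaussian isoperimetric inequality]\label{thm:isop}
Let $K>0$ and let $A$ be a Borel set with $0<\mm(A)<1$. Then \eqref{eq:isop} holds. In particular, setting $A^r:=\{x:\ \sfd(x,A)<r\}$,
$$
\liminf_{r\downarrow0}\frac{\mm(A^r)-\mm(A)}r\geq\sqrt K\,\Phi'\bigl(\Phi^{-1}(\mm(A))\bigr).
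$$
\end{theorem}
\begin{proof}
Fix $0<r'<r$, $\Lambda>0$ and $c_0\geq2\Lambda/(r-r')$, and let $b_0:=c_0r'$. We define
$$
U_0(x):=\max\bigl\{\Lambda+b_0-c_0\sfd(x,A),-\Lambda\bigr\},\qquad
V_0(y):=\begin{cases}-\Lambda&\text{if $y\in A$,}\\ \Lambda+b_0&\text{if $y\notin A$.}\end{cases}
$$
These functions satisfy the assumption of Proposition~\ref{prop:gauss}. Since $U_0=-\Lambda$ out of $A^r$, we have
\begin{equation}\label{eq:masses}
m_1:=\int\Phi(U_0)\,\d\mm\leq\mm(A^r)+\Phi(-\Lambda),\qquad
m_2:=\int\Phi(V_0)\,\d\mm\leq1-\Phi(\Lambda)\mm(A).
\end{equation}
Fix $x_0\in X$. The continuous representatives of $U_t$ and $V_t$ satisfy $U_t(x_0)+V_t(x_0)\geq b_t$. They are uniformly bounded, and by \eqref{eq:BL} their Lipschitz constants tend to $0$ as $t\to\infty$. By mass preservation and dominated convergence, $\Phi(U_t(x_0))\to m_1$ and $\Phi(V_t(x_0))\to m_2$. Therefore
$$
\Phi^{-1}(m_1)+\Phi^{-1}(m_2)\geq\lim_{t\to\infty}b_t=\frac{r'}{\sqrt{c_0^{-2}+K^{-1}}}.
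$$
Using \eqref{eq:masses} and the symmetry $\Phi^{-1}(1-m)=-\Phi^{-1}(m)$ we get
$$
\mm(A^r)+\Phi(-\Lambda)\geq\Phi\Bigl(\Phi^{-1}\bigl(\Phi(\Lambda)\mm(A)\bigr)+\frac{r'}{\sqrt{c_0^{-2}+K^{-1}}}\Bigr).
$$
It remains to let, in this order, $c_0\to\infty$, $\Lambda\to\infty$ and $r'\uparrow r$.
\end{proof}

Half-lines in the real line with the Gaussian measure of variance $1/K$ give equality in \eqref{eq:isop}. Approximations of their characteristic functions show that the constants in \eqref{eq:BL} and in the first estimate of \eqref{eq:intro-lip} cannot be improved either.

\section{Further comments and open directions}\label{sec:comments}

\subsection{Why a Harnack inequality}

The commutation inequality \eqref{eq:commutation} does not by itself characterize $\CD(K,\infty)$. If $X$ has more than one point but contains no nonconstant rectifiable curve, then $\Ch$ vanishes and $\sfH_t$ is the identity. So \eqref{eq:commutation} holds with $K=0$, while the space is not a length space and $\CD(0,\infty)$ fails. In the linear theory \cite{AGS-BE} such examples are excluded by a separate assumption linking the energy to the distance. The Harnack inequality \eqref{eq:harnack-1} already contains this link, and for this reason Theorem~\ref{thm:main} has no side condition.

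\subsection{Infinite measures}

We have worked with a finite measure, as is done in Sections~6 and 7 of \cite{AGS-density}. For locally finite measures satisfying $\CD(K,\infty)$ this is no restriction when $K>0$ or when $X$ is bounded, by the volume growth estimates of \cite{Sturm}. For $K\leq0$ and infinite $\mm$ the functional \eqref{eq:F} would have to be localized by a weight, and we have not carried this out.

\subsection{Finite dimension}

Our results apply to $\CD(K,N)$ spaces with finite measure, since these satisfy $\CD(K,\infty)$, but the estimates do not involve $N$. It is natural to expect that moving the two measures in \eqref{eq:inward} at different speeds leads to Harnack inequalities with two different times, and to a nonlinear version of the equivalence in \cite{EKS}. We do not prove this here. Nor do we obtain the L\'evy-Gromov inequality of \cite{CM} for branching spaces of finite dimension.

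\end{document}
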